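\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbf A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\title{Symbolic Matrices with Rank-Two Coefficients:\\
Skew Normal Forms and Deterministic Rank Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let \(M(x)=M_0+\sum_e x_eM_e\) be a symbolic matrix over a field, and
suppose that every \(M_e\) has rank at most two. We prove that the rank
of \(M(x)\) can be computed in deterministic polynomial time. No
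symmetry is assumed. Over a sufficiently large field, the algorithm
also finds a substitution attaining the rank. This settles the
rank-two case of Edmonds' problem, which contains linear matroid parity
and principal-minor equivalence. The algorithm is a local search, and
its exponent is a large constant given by a Ramsey number. The proof
compares the proper restrictions of a minimal counterexample with a
skew-symmetric normal form, then reaches that form by boundedly many
singleton pivots. As consequences, we obtain deterministic
polynomial-time identity tests for read-twice determinants and for
read-twice algebraic branching programs.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Edmonds' problem asks for the rank, over the field of rational
functions, of a matrix whose entries are affine in a set of
indeterminates \cite{Edmonds}. A random substitution finds this rank
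with high probability \cite{Lovasz79}. A deterministic polynomial-time
algorithm for all instances would imply circuit lower bounds \cite{KI}.
The instances are naturally graded by the ranks of the matrix
coefficients of the indeterminates.

For coefficients of rank one, the problem is solved by linear matroid
intersection \cite{Lovasz89}; see also \cite{Geelen99,IKS}. For
coefficients of rank two, polynomial-time algorithms are known under
further hypotheses. The skew-symmetric case is linear matroid parity
\cite{Lovasz89,GI}. Cunningham and Geelen treated submatrices of Tutte
matrices \cite{CG}, and Hirai and Iwamasa treated generic partitioned
matrices with \(2\times2\) blocks \cite{HI}. Chatterjee, Ghosh, Gurjar,
and Raj gave an algorithm for principal-minor equivalence \cite{CGGR},
a problem that Aravind et al.\ later placed in NC \cite{ACGGRS}. It
also reduces to the rank-two case, as we explain in
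Section~\ref{sec:applications}.

For arbitrary coefficients, Bl\"aser, Jindal, and Pandey gave a
deterministic approximation scheme \cite{BJP}. The noncommutative rank
is computable in polynomial time \cite{GGOW,IQS}, and Iwamasa has
recently studied it for coefficients of low rank \cite{Iwamasa}. It
exceeds the ordinary rank already for the generic skew-symmetric matrix
of order three. To our knowledge, no deterministic polynomial-time
algorithm was known for general coefficients of rank two, even when
each indeterminate occupies only two entries.

We give such an algorithm. Its correctness rests on a local-to-global
theorem for the pivots defined below.

Throughout, \(\F\) is a field and all index sets are finite. Our
algorithms need polynomially many distinct elements of \(\F\), and we
assume that these are supplied. A finite field that is too small is
replaced by an extension of logarithmic degree, found by exhaustive
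search. This does not change the rank of a symbolic matrix.

\begin{definition}\label{def:pivot}
A block matrix on \(E\) is a matrix \(\bA\) whose rows and columns both
include the indices \((e,1),(e,2)\) for \(e\in E\). Further rows and
columns are allowed. An element \(e\) stands for its two indices, so
\(\bA(e,g)\) is a \(2\times2\) matrix. Let \(A=\bA[E,E]\) and
\(X=\bigoplus_{e\in E}x_eI_2\). The pivot of \(\bA\) at \(x\) is
\begin{equation}\label{eq:pivot}
 \bA^x=\bA+\bA[\,\cdot\,,E]\,X(I-AX)^{-1}\,\bA[E,\,\cdot\,].
\end{equation}
\end{definition}

Let \(\cO\) be the ring of rational functions in \((x_e)_{e\in E}\)
that are regular at the origin. The entries of \(\bA^x\) belong to
\(\cO\). We say that \(f\in\cO\) vanishes on \(S\subseteq E\) if it
becomes zero when the variables outside \(S\) are set to zero. We write
\(f|_s\) for the result of setting only \(x_s=0\), and \(\partial_e\)
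for differentiation in \(x_e\).

Definition~\ref{def:tests} lists certain polynomials in the entries of
a block matrix, called tests. They include the entries themselves, have
degree at most five, and are polynomially many in number.

\begin{definition}\label{def:settled}
A block matrix \(\bA\) is \(\kappa\)-settled if, for every test \(t\)
with \(t(\bA)=0\), the function \(t(\bA^x)\) vanishes on every set of
at most \(\kappa\) elements.
\end{definition}

Let \(m\) be the six-colour Ramsey number \(R(4,4,4,3,3,3)\), and put
\(\kappa=3m+1\).

\begin{theorem}\label{thm:settled}
If \(\bA\) is a \(\kappa\)-settled block matrix over any field, then
every zero entry of \(\bA\) is identically zero in \(\bA^x\).
\end{theorem}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with the following property. Given
matrices \(M_0\) and \(M_e\) \((e\in E)\) of the same shape over
\(\F\), with \(\operatorname{rank}M_e\le2\) for every \(e\in E\), it
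computes the rank of
\[
 M(x)=M_0+\sum_{e\in E}x_eM_e
\]
over \(\F(x)\), and a point at which this rank is attained. It uses
polynomially many field operations. Over \(\mathbb Q\) and over finite
fields, its bit complexity is polynomial.
\end{theorem}

The exponent is a constant multiple of \(\kappa\), so the algorithm is
not practical. Some lower bound on the field size is needed to attain
the rank: over a small field, finding the best substitution is NP-hard
even when each variable occurs twice \cite{HKY}.

The plan of the proof comes from the work of Deng and Zhang on real
principal-minor detectors \cite{DZ}. They take a minimal
counterexample, put its proper restrictions into a normal form built
from a skew-symmetric matrix, and exploit the fact that singleton
pivots give further minimal counterexamples. We follow this plan, and
Lemma~\ref{lem:connected} adapts their induction along shortest paths.
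Their local normal form is supplied by \cite{CGGR}. In our setting a
restriction need not have a skew-symmetric form, as
Example~\ref{ex:orders} shows. Lemma~\ref{lem:few-twins} proves instead
that a bounded set meets every obstruction to that form.

Rank maximization by local search is due to Geelen
\cite{Geelen99,Geelen00}, and changes of boundedly many variables are
used in \cite{BJP}. Lemma~\ref{lem:components} is modelled on the
decompositions of matching theory, as in \cite{GI}. Reduction to a
function that vanishes on all coordinate hyperplanes appears in the
work of Shpilka and Volkovich \cite{SV}. The factorizations in
Section~\ref{sec:factorization} are in the spirit of those of Al
Ahmadieh and Vinzant \cite{AV}. None of these results is needed in the
proof.

Sections~\ref{sec:normal-form} and~\ref{sec:components} give two
sufficient conditions for an entry to vanish identically.
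Section~\ref{sec:factorization} studies entries that do vanish.
Section~\ref{sec:main-proof} proves both theorems.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Pivots and networks}

Pad \(\bA\) with zeros to make it square, and extend \(X\) by zeros.
Then \(\bA^x=\bA(I-X\bA)^{-1}\). The factorization
\(I-(X+Y)\bA=(I-Y\bA^x)(I-X\bA)\) gives
\begin{equation}\label{eq:group}
 (\bA^x)^y=\bA^{x+y},\qquad
 \partial_e\bA^x=\bA^x[\,\cdot\,,e]\,\bA^x[e,\,\cdot\,].
\end{equation}
Thus every pivot is a composition of commuting singleton pivots.

A network on \(T\) is a triple \(\cN=(R,A,C)\), where \(R\) is a row,
\(A\) is a square matrix, and \(C\) is a column, all indexed by
\(T\times\{1,2\}\). Its transfer function is
\[
 \varphi=RX(I-AX)^{-1}C\in\cO.
\]
We write \(R_e\) and \(C_e\) for the parts of \(R\) and \(C\) at \(e\).
Pivoting the block matrix
\(\left(\begin{smallmatrix}0&R\\C&A\end{smallmatrix}\right)\) at a
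point \(\xi\) gives a network \(\cN^\xi=(R^\xi,A^\xi,C^\xi)\). By
\eqref{eq:group}, its transfer function is
\(\varphi(\xi+y)-\varphi(\xi)\). We have
\[
 C^x=(I-AX)^{-1}C,\qquad R^x=R(I-XA)^{-1}.
\]

\begin{definition}
A network is full if \(R_e\ne0\) and \(C_e\ne0\) for every \(e\in T\).
It is null if \(\varphi=0\), and \(j\)-null if \(\varphi\) vanishes on
every set of at most \(j\) elements. It is critical if \(\varphi\ne0\)
and \(\varphi|_s=0\) for every \(s\in T\).
\end{definition}

For \(S\subseteq T\), let \(\cN[S]\) be the restriction of \(R,A,C\) to
\(S\). Its transfer function is obtained by setting the other variables
to zero. The generic point of \(S\) has coordinates \(x_e\) on \(S\)
and zero elsewhere. Let \(\cN^S\) be the pivot at this point, regarded
as a network over the field \(\F(x_e:e\in S)\), and put
\[
 \cN/S=\cN^S[T\setminus S].
\]
Both \(\cN[S]\) and \(\cN^S\) are full if \(\cN\) is full, and null if
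\(\cN\) is null.

If \(\cN\) is critical and \(S\ne T\), then \(\cN/S\) is critical.
Indeed, \(\varphi\) vanishes on \(S\), so the transfer function of
\(\cN/S\) is \(\varphi\) itself, viewed as a function of the variables
outside \(S\). A critical network on \(j+1\) elements is \(j\)-null.

\subsection{Frames, defects, and tests}

Let \(\cN\) be full and \(1\)-null. The linear terms of \(\varphi\)
give \(R_eC_e=0\). For each \(e\), fix \(\iota=\iota(e)\in\{1,2\}\)
with \(R_{e,\iota}\ne0\). Then \(C_{e,3-\iota}\ne0\). With
\(\varepsilon_1,\varepsilon_2\) the standard columns, put
\[
 D_e=\varepsilon_\iota/R_{e,\iota},\qquad
 L_e=\varepsilon_{3-\iota}^T/C_{e,3-\iota}.
\]
The basis \((C_e,D_e)\) is the frame at \(e\). Its dual basis is
\((L_e,R_e)\). Define
\begin{equation}\label{eq:blocks}
 \begin{pmatrix}b(e,g)&d(e,g)\\a(e,g)&c(e,g)\end{pmatrix}
 =\begin{pmatrix}L_e\\R_e\end{pmatrix}A(e,g)
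  \begin{pmatrix}C_g&D_g\end{pmatrix}.
\end{equation}
A change of basis in each block commutes with \(X\), so it preserves
\(\varphi\). In frame coordinates, \(C_e=(1,0)^T\), \(R_e=(0,1)\), and
\(A(e,g)\) is the left side of \eqref{eq:blocks}. The defects of
\(\cN\) are
\begin{equation}\label{eq:defects}
\begin{aligned}
 \delta(e,g)&=c(e,g)-c(e,e)-b(g,e)+b(e,e),\\
 \sigma(e,g)&=d(e,g)+d(g,e)-d(e,e)-d(g,g).
\end{aligned}
\end{equation}

Keeping the indices \(\iota(e)\) fixed, evaluate these formulas on
\(\cN^x\). The denominators are nonzero at the origin, so we obtain
functions \(a^x(e,g)\), \(\delta^x(e,g)\), and \(\sigma^x(e,g)\) in
\(\cO\). The corresponding quantities for \(\cN[S]\), \(\cN^S\), and
\(\cN/S\) are obtained from them by setting variables to zero.

\begin{definition}\label{def:tests}
Let \(\bA\) be a block matrix on \(E\). For each row \(i\) and column
\(j\), put \(R=\bA[i,E]\), \(A=\bA[E,E]\), and \(C=\bA[E,j]\). The
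tests are the following polynomials in the entries of \(\bA\), taken
over all \(i,j\) and all distinct \(e,g\in E\):
\begin{enumerate}
\item the entry \(\bA(i,j)\);
\item the product \(a(e,g)=R_eA(e,g)C_g\);
\item for each of the four choices of \(\iota(e),\iota(g)\), the
 expression \(\delta(e,g)\) multiplied by its common denominator
 \(R_{e,\iota(e)}C_{e,3-\iota(e)}R_{g,\iota(g)}C_{g,3-\iota(g)}\).
\end{enumerate}
\end{definition}

\section{The skew normal form}\label{sec:normal-form}

Let \(J\) be the direct sum of copies of
\(\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\). In
frame coordinates, the defects are entries of \(JA+(JA)^T\), up to sign
and a correction by the diagonal blocks. They therefore measure the
failure of \(JA\) to be skew-symmetric. The next lemma shows that they
control the transfer function.

\begin{lemma}\label{lem:identity}
Let \(\cN\) be full and \(2\)-null. Then \(a(e,e)=0\) and
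\(a(e,g)=-a(g,e)\). There are \(p_e,q_e,\psi\in\cO\), with
\(\psi(0)=1\), such that
\begin{equation}\label{eq:identity}
 \psi\varphi=\sum_{e\ne g}\delta(e,g)p_eq_g
             -\sum_{\{e,g\}}\sigma(e,g)q_eq_g.
\end{equation}
The second sum is over unordered pairs. Up to terms of higher degree,
\(p_e=x_e\) and \(q_e=x_e\sum_g a(e,g)x_g\).
\end{lemma}

\begin{proof}
Use frame coordinates. Put \(z=X(I-AX)^{-1}C\) and write
\(z_e=(p_e,q_e)^T\). Then \(\varphi=\sum_eq_e\) and
\(z_e=x_e(C+Az)_e\), which gives the stated initial terms. The
quadratic part of \(\varphi\) is \(\sum_{e,g}a(e,g)x_ex_g\). It is
zero, which proves the assertions about \(a\).

The vectors \(z_e\) and \((C+Az)_e\) are parallel. Hence
\[
 q_e=p_e\sum_g\bigl(a(e,g)p_g+c(e,g)q_g\bigr)
    -q_e\sum_g\bigl(b(e,g)p_g+d(e,g)q_g\bigr).
\]
Sum over \(e\). The terms involving \(a\) cancel, so
\[
 \varphi=\sum_{e,g}\bigl(c(e,g)-b(g,e)\bigr)p_eq_g
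         -\sum_{e,g}d(e,g)q_eq_g.
\]
Substituting \eqref{eq:defects} and using \(\sum_gq_g=\varphi\) gives
\eqref{eq:identity}, with
\[
 \psi=1+\sum_e\bigl(b(e,e)-c(e,e)\bigr)p_e+\sum_ed(e,e)q_e.\qedhere
\]
\end{proof}

The graph of a full \(2\)-null network has vertex set \(T\), and \(eg\)
is an edge when \(a(e,g)\ne0\).

\begin{lemma}\label{lem:local}
Let \(\cN\) be full and \(3\)-null.
\begin{enumerate}
\item If \(eg\) is an edge, then
 \(\delta(e,g)=\delta(g,e)=\sigma(e,g)=0\).
\item If \(lh\) is an edge and a third vertex \(r\) is adjacent to
 neither end, then \(\delta(r,l)=\delta(r,h)\).
\item If \(e\) and \(g\) have a common neighbour, then
 \(\delta(e,g)\ne0\) if and only if \(\delta(g,e)\ne0\).
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:identity}, the cubic part of \(\varphi\) is
\[
 \sum_{e,g,h}\delta(e,g)a(g,h)x_ex_gx_h,
\]
and it is zero. The coefficient of \(x_e^2x_g\) is
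\(\delta(e,g)a(g,e)\). Thus both values of \(\delta\) vanish on an edge
\(eg\). Equation~\eqref{eq:identity} for the null network
\(\cN[\{e,g\}]\) now reads \(\sigma(e,g)q_eq_g=0\), where \(q_e\) and
\(q_g\) are nonzero. This proves (1).

In (2), the coefficient of \(x_rx_lx_h\) is
\(a(l,h)(\delta(r,l)-\delta(r,h))\). In (3), let \(k\) be a common
neighbour. By (1), the coefficient of \(x_ex_gx_k\) is
\(\delta(e,g)a(g,k)+\delta(g,e)a(e,k)\). Both assertions follow.
\end{proof}

\begin{definition}
A twin triple is a triple \((e,g,k)\) of distinct elements such that
\(ke\) and \(kg\) are edges and \(\delta(e,g)\ne0\).
\end{definition}

\begin{lemma}\label{lem:connected}
Let \(\cN\) be full and \(4\)-null. If its graph is connected and it
has no twin triple, then \(\cN\) is null.
\end{lemma}

\begin{proof}
Suppose that \(\delta(r,l)\ne0\), and choose such a pair at minimum
distance. By Lemma~\ref{lem:local}(1), the distance is at least two. It
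is not two, since there is no twin triple. Let \(h\) precede \(l\) on a
shortest path from \(r\). Then \(r\) is adjacent to neither \(h\) nor
\(l\), and Lemma~\ref{lem:local}(2) gives \(\delta(r,h)\ne0\). This
contradicts the choice of the pair. Hence \(\delta=0\).

We show that \(\sigma\) vanishes on a pair by induction on its distance
\(j\ge1\). Let \(v_0,\ldots,v_j\) be a shortest path, and restrict
\(\cN\) to its vertices. The path is induced. By induction, \(\sigma\)
vanishes on every pair of its vertices other than \(\{v_0,v_j\}\).
Equation~\eqref{eq:identity} shows that the quartic part of the
restricted transfer function is
\[
 -\sigma(v_0,v_j)\,a(v_0,v_1)\,a(v_j,v_{j-1})\,
 x_{v_0}x_{v_1}x_{v_{j-1}}x_{v_j}.
\]
It involves at most four variables, so \(\sigma(v_0,v_j)=0\). All
defects now vanish, and \eqref{eq:identity} gives \(\varphi=0\).
\end{proof}

\begin{example}\label{ex:orders}
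Take two linear orders on \(T\). Put \(C_e=(1,1)^T\) and
\(R_e=(1,-1)\). Let \(A(e,g)\) be diagonal, with \(i\)th entry \(1\) if
\(g\) precedes \(e\) in the \(i\)th order, and \(0\) otherwise. Each
coordinate computes \(\prod_e(1+x_e)-1\), so the network is null. Its
edges are the pairs on which the orders disagree. If \(g\) precedes
\(e\) in both orders, then \(\delta(e,g)=1\). Thus a null network can
have many disjoint twin triples.
\end{example}

\section{Reduction to connected components}\label{sec:components}

\begin{lemma}\label{lem:components}
Let \(\cN\) be full and \(3\)-null, and let \(T_1,\ldots,T_t\) be the
vertex sets of the components of its graph. Suppose that, whenever
\(e\) and \(g\) lie in different components, \(a^x(e,g)\) vanishes on
every set of at most two elements. If every \(\cN[T_i]\) is null, then
\(\cN\) is null.
\end{lemma}

\begin{proof}
Use frame coordinates, and let \(e,g\) lie in different components.

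\emph{The entries \(b\) and \(c\).}
Apply \eqref{eq:group} to each factor of
\(a^x(e,g)=R_e^xA^x(e,g)C_g^x\). Using \(a(e,g)=0\) and the
antisymmetry of \(a\), we obtain
\begin{equation}\label{eq:derivative}
 \partial_ha^x(e,g)\big|_{x=0}
 =a(e,h)\bigl(b(h,g)-b(e,g)\bigr)+a(h,g)\bigl(c(e,h)-c(e,g)\bigr).
\end{equation}
The left side is zero by hypothesis. If \(h\) is adjacent to \(e\),
then \(a(h,g)=0\), so \(b(h,g)=b(e,g)\). If \(h\) is adjacent to \(g\),
then \(c(e,h)=c(e,g)\) in the same way.

\emph{The entries \(d\).}
Let \(eh\) and \(gk\) be edges. The network \(\cN^{\{k\}}\) is full and
\(2\)-null, and \(eh\) is one of its edges. In this network, \(a(e,g)\)
and \(a(h,g)\) are zero. The derivative in \eqref{eq:derivative} is
also zero there, because \(a^x(e,g)\) vanishes on \(\{h,k\}\). The
preceding argument therefore applies to \(\cN^{\{k\}}\). When \(x_k\)
is the only nonzero variable, it gives
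\[
 A^x(u,g)C_g^x=\beta\,C_u^x\qquad(u\in\{e,h\})
\]
with the same function \(\beta\) for both choices of \(u\). Compare
first coordinates and differentiate at \(x_k=0\). The derivative of
\(\beta\) is
\[
 b(u,k)b(k,g)+b(u,g)b(g,k)-b(u,g)b(u,k)
 +a(k,g)\bigl(d(u,k)-d(u,g)\bigr).
\]
The first three terms do not depend on \(u\). Hence
\[
 d(e,k)-d(e,g)=d(h,k)-d(h,g).
\]

\emph{Assembling the components.}
Fix \(i\ne j\), and let \(e\in T_i\) and \(g\in T_j\) vary. By
connectivity, \(b(e,g)\) depends only on \(g\), and \(c(e,g)\) depends
only on \(e\). Also, \(d(e,g)\) is a function of \(e\) plus a function
of \(g\). Thus
\[
 A(e,g)=C_eP_g+Q_eR_g
\]
for some rows \(P_g\) and columns \(Q_e\), which may depend on \(i,j\).

Let \(\mathbf C\) have \(t\) columns, the \(i\)th being equal to \(C\)
on \(T_i\) and zero elsewhere. Define \(\mathbf R\), with \(t\) rows,
similarly. Let \(A_0\) be the direct sum of the matrices
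\(A[T_i,T_i]\). We have shown that
\[
 A-A_0=\mathbf CP+Q\mathbf R
\]
for some matrices \(P,Q\). Put \(G=X(I-A_0X)^{-1}\). Every
\(\cN[T_i]\) is null, so \(\mathbf RG\mathbf C=0\). Consequently
\((A-A_0)G\mathbf C=\mathbf C(PG\mathbf C)\). In formal power series,
\[
 \mathbf RX(I-AX)^{-1}\mathbf C
 =\sum_{j\ge0}\mathbf RG\bigl((A-A_0)G\bigr)^j\mathbf C
 =\sum_{j\ge0}\mathbf RG\mathbf C\,(PG\mathbf C)^j=0.
\]
The sum of the entries of this matrix is \(\varphi\).
\end{proof}

\section{Factorization in null networks}\label{sec:factorization}

In this section, \(\cN\) is full and null. We use its frame
coordinates. Two distinct elements \(e,g\) are joined if
\(a^x(e,g)\ne0\). The joined pairs are the edges of the null network
\(\cN^T\), so this relation is symmetric. A polynomial vector is
primitive if its entries have no nonconstant common factor.

\begin{lemma}\label{lem:factorization}
There are polynomials \(v,v',\gamma_e,\gamma'_e\) with constant term
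\(1\), and primitive vectors \(\eta_e=(\eta_{e,1},\eta_{e,2})^T\) with
\(\eta_e(0)=(1,0)^T\), such that
\[
 vC_e^x=\gamma_e\eta_e,\qquad
 v'R_e^x=\gamma'_e\,(-\eta_{e,2},\ \eta_{e,1}).
\]
They have the following properties.
\begin{enumerate}
\item The entries of \(\gamma_e\eta_e\) and \(\gamma'_e\eta_e\) have
 degree at most one in each variable, and do not involve \(x_e\). In
 particular, neither \(\gamma_e\) nor \(\gamma'_e\) shares a variable
 with \(\eta_e\).
\item The function \(a^x(e,g)\) is \(\det(\eta_e,\partial_g\eta_e)\)
 times a unit of \(\cO\). The elements \(e,g\) are joined if and only
 if \(\eta_e\) involves \(x_g\).
\item We have
 \(\delta(g,e)=\partial_g\gamma'_e(0)-\partial_g\gamma_e(0)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(f=\det(I-AX)\) and
\[
 H=\begin{pmatrix}0&RX\\-C&I-AX\end{pmatrix}.
\]
Since \(\varphi=0\) and \(f\ne0\), the matrix \(H\) has corank one, and
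\[
 \operatorname{adj}H
 =f\begin{pmatrix}1\\C^x\end{pmatrix}\begin{pmatrix}1&-R^xX\end{pmatrix}.
\]
Scale these two kernel vectors to primitive polynomial vectors
\(w=v\binom{1}{C^x}\) and \(u=u_0(1,-R^xX)\). By Gauss's lemma,
\(\operatorname{adj}H\) is a polynomial multiple of \(wu\). In
particular, \(v\) divides \(f\), and we may take \(v(0)=1\).

The variable \(x_e\) occurs in only two columns of \(H\). Hence the
entries of \(\operatorname{adj}H\) have degree at most two in \(x_e\),
and those in the two rows at \(e\) have degree at most one. The part of
\(u\) at \(e\) is nonzero and divisible by \(x_e\). It follows that
\(w\) has degree at most one in \(x_e\), and that its part \(vC_e^x\)
does not involve \(x_e\). The transposed network \((C^T,A^T,R^T)\) is
also full and null. It gives a polynomial \(v'\) with the same
properties for \(R^x\).

By \eqref{eq:group}, \(R_e^xC_e^x=\partial_e\varphi=0\). Extracting
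primitive parts gives the stated factorizations and (1).

Equation~\eqref{eq:group} also gives
\[
 a^x(e,g)=R_e^x\,\partial_gC_e^x
 =\frac{\gamma_e\gamma'_e}{vv'}\det(\eta_e,\partial_g\eta_e).
\]
Write \(\eta_e=\eta'+x_g\eta''\), where \(\eta',\eta''\) are free of
\(x_g\). The determinant equals \(\det(\eta',\eta'')\). If it is zero
and \(\eta''\ne0\), then the entries of \(\eta_e\) have a common factor
involving \(x_g\), contrary to primitivity. This proves (2).

Finally, differentiate the first coordinate of \(vC_e^x\) at the
origin. The result is \(\partial_gv(0)+b(e,g)\). It is zero for
\(e=g\), so
\[
 \partial_g(\gamma_e\eta_{e,1})(0)=b(e,g)-b(g,g).
\]
The second coordinate of \(v'R_e^x\) similarly gives
\(\partial_g(\gamma'_e\eta_{e,1})(0)=c(g,e)-c(g,g)\). Subtraction
proves (3).
\end{proof}

The next lemma describes the elements \(l\) for which the substitution
\(x_l=0\) destroys a joined pair.

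\begin{lemma}\label{lem:survival}
Let \(h,h',l\) be distinct. Suppose that \(h,h'\) are joined and that
\(a^x(h,h')|_l=0\).
\begin{enumerate}
\item The element \(l\) is joined to both \(h\) and \(h'\).
\item If a fourth element \(r\) satisfies \(\delta(r,l)\ne0\), then
 \(\delta(r,h)\ne0\) or \(\delta(r,h')\ne0\).
\end{enumerate}
\end{lemma}

\begin{proof}
If \(l\) is not joined to \(h\), then the nonzero polynomial
\(\det(\eta_h,\partial_{h'}\eta_h)\) is free of \(x_l\).
Lemma~\ref{lem:factorization}(2) then gives \(a^x(h,h')|_l\ne0\). The
same argument applies to \(h'\), which proves (1).

For (2), suppose that \(\delta(r,h)=\delta(r,h')=0\). We apply
Lemma~\ref{lem:local} to \(\cN^T\). Since \(\delta^x(r,l)\ne0\), the
elements \(r,l\) are not joined. If \(r\) were not joined to \(h\), we
would have \(\delta^x(r,h)=\delta^x(r,l)\), which fails at the origin.
Thus \(r\) is joined to \(h\), and likewise to \(h'\).

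\emph{Two linear conditions on \(\eta_h\).}
Let \(K_0\) be the field generated over \(\F\) by the variables other
than \(x_l,x_r,x_{h'}\), and put \(K=K_0(x_{h'})\). Both \(\eta_l\) and
\(\eta_r\) involve \(x_{h'}\). By Lemma~\ref{lem:factorization}(1),
there are \(\alpha,\alpha',\beta,\beta'\in K_0\) such that, up to
nonzero factors in \(K_0\),
\[
 \gamma_l=1+\beta x_r,\quad \gamma'_l=1+\beta'x_r,\quad
 \gamma_r=1+\alpha x_l,\quad \gamma'_r=1+\alpha'x_l.
\]
Lemma~\ref{lem:factorization}(3) and \(\delta(r,l)\ne0\) give
\(\beta\ne\beta'\). The entries of \(\eta_l\) and \(\eta_r\), and the
polynomials \(\gamma_h,\gamma'_h\), all belong to \(K\).

Let \(\xi\) be the generic point of \(T\setminus\{l,r\}\). Pivoting
first at \(\xi\) and then at \(l,r\) gives, for every \(e\),
\[
 \gamma_e\eta_e=vC_e^\xi+A^\xi(e,l)\,x_l\gamma_l\eta_l
                        +A^\xi(e,r)\,x_r\gamma_r\eta_r.
\]
The case \(e=l\) shows that \(v\) lies in the \(K\)-span of
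\(\gamma_l\), \(x_l\gamma_l\), and \(x_r\gamma_r\). The case \(e=h\)
then shows that both entries of \(\eta_h\) lie in this span. Every
polynomial \(F=F_0+F_1x_l+F_2x_r+F_3x_lx_r\) in the span satisfies
\[
 F_3=\beta F_1+\alpha F_2-\alpha\beta F_0,
\]
as one checks on the three generators. The transposed network shows
that the entries of \(\eta_h\) also satisfy this equation with
\(\alpha',\beta'\) in place of \(\alpha,\beta\). Since
\(\beta\ne\beta'\), the two equations express \(F_1\) and \(F_3\) as
\(K_0\)-linear combinations of \(F_0\) and \(F_2\). Hence
\begin{equation}\label{eq:recovery}
 \eta_h=\Theta(\eta_h|_l),
\end{equation}
where \(\Theta\) is a \(K\)-linear map, applied entrywise, from the
span of \(1,x_r\) to the span of \(1,x_l,x_r,x_lx_r\). The matrix of
\(\Theta\) in these bases has entries in \(K_0\).

\emph{Restriction to \(x_l=0\).}
Write \(\eta_h|_l=\mu\zeta\), where \(\mu\) is a polynomial and
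\(\zeta\) is primitive. Since \(a^x(h,h')|_l=0\), we have
\(\det(\zeta,\partial_{h'}\zeta)=0\). As in the proof of
Lemma~\ref{lem:factorization}, \(\zeta\) is free of \(x_{h'}\).

The element \(l\) is not joined to \(r\). Part (1), applied to the
joined pair \(h,r\), therefore gives \(a^x(h,r)|_l\ne0\). Thus
\(\zeta\) involves \(x_r\), and \(\mu\) does not. Now \(\mu\in K\), so
\eqref{eq:recovery} gives \(\eta_h=\mu\Theta(\zeta)\). The vector
\(\Theta(\zeta)\) is free of \(x_{h'}\). It follows that
\(\det(\eta_h,\partial_{h'}\eta_h)=0\), although \(h,h'\) are joined.
\end{proof}

\section{Proof of the main theorems}\label{sec:main-proof}

We first show that a critical network has few disjoint twin triples.
Pivots then remove these triples from a minimal counterexample.

\subsection{Witnesses and twin triples}

In this subsection, \(\cN\) is full and critical, and \(|T|\ge5\). In
particular, \(\cN\) is \(4\)-null. An element \(s\notin\{e,g\}\) is a
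witness for the pair \(eg\) if \(a^x(e,g)|_s\ne0\). Equivalently,
\(e,g\) are joined in the null network \(\cN[T\setminus\{s\}]\). A pair
is linked if it has at least two witnesses. If \(eg\) is an edge of
\(\cN\), then every other element is a witness for it.

\begin{lemma}\label{lem:witnesses}
The following statements hold.
\begin{enumerate}
\item If \(eg\) is linked, then \(\delta(e,g)=\delta(g,e)=0\).
\item Any four elements contain a linked pair.
\item There are no three elements each of which is a witness for the
 other two.
\item Let \(hh'\) be linked, and let \(l,r\) be two further elements.
 If \(\delta(r,l)\ne0\) and \(\delta(r,h)=\delta(r,h')=0\), then \(l\)
 is a witness for \(hh'\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(s\) be a witness for \(eg\). Apply Lemma~\ref{lem:local}(1) to
\(\cN[T\setminus\{s\}]\), pivoted at its generic point. This gives
\begin{equation}\label{eq:witness}
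 \delta^x(e,g)|_s=\delta^x(g,e)|_s=\sigma^x(e,g)|_s=0.
\end{equation}
Evaluation at the origin proves (1).

For (2), let \(|U|=4\), and consider the critical network
\(\cN/(T\setminus U)\). Suppose that its graph has no edge. Then all
its blocks are upper triangular in frame coordinates. They preserve the
span of the first coordinates, which contains \(C\) and is annihilated
by \(R\). The network is therefore null, a contradiction. So it has an
edge \(eg\). The function \(a^x(e,g)\) stays nonzero when all variables
in \(U\) are set to zero. Both other elements of \(U\) are thus
witnesses for \(eg\).

For (3), suppose that \(U\) consists of three such elements. The
critical network \(\cN/(T\setminus U)\) is full and \(2\)-null. By
\eqref{eq:witness}, all its defects vanish. It is null by
Lemma~\ref{lem:identity}, a contradiction.

For (4), choose a witness \(s\ne r\) for \(hh'\). We may assume that
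\(s\ne l\). Apply Lemma~\ref{lem:survival}(2) to
\(\cN[T\setminus\{s\}]\). It shows that \(a^x(h,h')\) stays nonzero
when \(x_s=x_l=0\). Hence \(a^x(h,h')|_l\ne0\).
\end{proof}

\begin{lemma}\label{lem:few-twins}
The network \(\cN\) does not have \(m\) pairwise disjoint twin triples.
\end{lemma}

\begin{proof}
Suppose that \((e_i,g_i,k_i)\), for \(1\le i\le m\), are disjoint twin
triples. By Lemma~\ref{lem:local}(3), both \(\delta(e_i,g_i)\) and
\(\delta(g_i,e_i)\) are nonzero. Colour each pair \(\{i,j\}\) by the
first of the following statements that holds:
\begin{center}
\begin{tabular}{lll}
1. \(e_ie_j\) is not linked; & 2. \(g_ig_j\) is not linked; &
3. \(k_ik_j\) is not linked;\\
4. \(e_ie_j\) is an edge; & 5. \(g_ig_j\) is an edge; &
6. none of these holds.
\end{tabular}
\end{center}
Lemma~\ref{lem:witnesses}(2) excludes a monochromatic \(K_4\) in
colours 1--3. Lemma~\ref{lem:witnesses}(3) excludes a monochromatic
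triangle in colours 4 and 5. By the choice of \(m\), there is a
triangle of colour 6. We may assume that its indices are \(1,2,3\).
Below, \(i\) and \(j\) are distinct members of \(\{1,2,3\}\).

Parts (1) and (2) of Lemma~\ref{lem:local} give the following rule for
distinct \(r,l,h\):
\begin{equation}\label{eq:forcing}
 \delta(r,l)\ne0,\quad \delta(r,h)=0,\quad lh\text{ is an edge}
 \quad\Longrightarrow\quad rh\text{ is an edge}.
\end{equation}
The pair \(e_ie_j\) is linked, so \(\delta(e_i,e_j)=0\). If
\(\delta(e_i,k_j)\ne0\), then \eqref{eq:forcing} with
\((r,l,h)=(e_i,k_j,e_j)\) makes \(e_ie_j\) an edge, contrary to its
colour. The same reasoning applies to \(g_ig_j\). Hence
\begin{equation}\label{eq:cross}
 \delta(e_i,k_j)=\delta(g_i,k_j)=0.
\end{equation}

Suppose that \(\delta(g_i,e_j)\ne0\). By \eqref{eq:cross} and
\eqref{eq:forcing}, with \((r,l,h)=(g_i,e_j,k_j)\), the pair \(g_ik_j\)
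is an edge. So is \(g_ik_i\). Thus \(k_i\) is a witness for \(g_ik_j\),
and \(k_j\) is a witness for \(g_ik_i\). We also have
\[
 \delta(e_i,g_i)\ne0,\qquad \delta(e_i,k_i)=\delta(e_i,k_j)=0.
\]
The pair \(k_ik_j\) is linked, so Lemma~\ref{lem:witnesses}(4) makes
\(g_i\) a witness for it. The elements \(g_i,k_i,k_j\) contradict
Lemma~\ref{lem:witnesses}(3).

Therefore \(\delta(g_i,e_j)=0\) whenever \(i\ne j\). Apply
Lemma~\ref{lem:witnesses}(4) with \(l=e_i\) and \(r=g_i\). It shows
that each of \(e_1,e_2,e_3\) is a witness for the other two. This again
contradicts Lemma~\ref{lem:witnesses}(3).
\end{proof}

\subsection{Settled matrices}

\begin{proof}[Proof of Theorem~\ref{thm:settled}]
Suppose that the assertion fails for a \(\kappa\)-settled matrix
\(\bA\).

\emph{A minimal counterexample is full.}
Choose \(T\subseteq E\) of minimum size such that, for some zero entry
\(\bA(i,j)\), the function \(\bA^x(i,j)\) does not vanish on \(T\). Let
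\[
 \cN=(R,A,C)=\bigl(\bA[i,T],\ \bA[T,T],\ \bA[T,j]\bigr).
\]
Its transfer function \(\varphi\) is the restriction of \(\bA^x(i,j)\)
to \(T\). Minimality shows that \(\cN\) is critical. Entries are tests,
so \(|T|>\kappa\).

Let \(e\in T\), and let \(\xi\) be the generic point of
\(T\setminus\{e\}\). Since \(\varphi(\xi)=0\),
equation~\eqref{eq:group} gives
\[
 \varphi=R_e^\xi\,x_e\bigl(I-x_eA^\xi(e,e)\bigr)^{-1}C_e^\xi.
\]
Thus \(R_e^\xi\) and \(C_e^\xi\) are nonzero. Their coordinates are
entries of \(\bA^\xi\). By the minimality of \(T\), a zero entry of
\(\bA\) remains zero in \(\bA^\xi\). Hence \(R_e\) and \(C_e\) are
nonzero, and \(\cN\) is full.

\emph{Pivoting out the twin triples.}
Let \(S\) be the union of a maximal family of disjoint twin triples of
\(\cN\). Lemma~\ref{lem:few-twins} gives \(|S|\le3m-3\). Put
\(\cN'=\cN/S\). This network is full and critical. It has at least
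\((\kappa+1)-(3m-3)=5\) elements, so it is \(4\)-null.

Let \(e,g\in T\setminus S\) be distinct. If \(a(e,g)\) or
\(\delta(e,g)\) is nonzero in \(\cN\), then it is nonzero in \(\cN'\).
If it is zero in \(\cN\), then the corresponding test is zero at
\(\bA\). Since \(|S|+2\le\kappa\), that test vanishes on \(S\cup U\)
whenever \(|U|\le2\). The graph of \(\cN'\) is therefore the subgraph
induced by \(T\setminus S\) in the graph of \(\cN\). By the maximality
of the family, \(\cN'\) has no twin triple. Moreover, for every nonedge
\(eg\) of \(\cN'\), its function \(a^x(e,g)\) vanishes on every set of
at most two elements.

\emph{The contradiction.}
If the graph of \(\cN'\) is connected, then \(\cN'\) is null by
Lemma~\ref{lem:connected}. Otherwise every component is a proper subset
of \(T\setminus S\). The restrictions of the critical network \(\cN'\)
to these components are null, so \(\cN'\) is null by
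Lemma~\ref{lem:components}. In both cases we contradict the criticality
of \(\cN'\).
\end{proof}

\subsection{The algorithm}

\begin{lemma}\label{lem:search}
Given a block matrix \(\bA\) on \(E\), one can find, with polynomially
many field operations, a point \(\xi\) such that \(\bA^\xi\) is defined
and \(\kappa\)-settled.
\end{lemma}

\begin{proof}
Let \(\tau\) be the number of tests, and put \(f=\det(I-AX)\). The
polynomial \(f\) and the entries of \(f\bA^x\) are determinants in
which each variable occupies at most two columns. For every test \(t\),
the function \(f^5t(\bA^x)\) is therefore a polynomial of degree at
most ten in each variable. Call it the numerator of \(t\).

Choose \(\Lambda\subseteq\F\) with \(0\in\Lambda\) and
\(|\Lambda|=10\tau+3\), and start at \(\xi=0\). Examine all points of
\(\Lambda^E\) that differ from \(\xi\) in at most \(\kappa\)
coordinates and at which \(f\) is nonzero. If more tests are nonzero at
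one of these points than at \(\xi\), move to it and repeat. There are
at most \(\tau\) moves, and each round examines
\(O((|E||\Lambda|)^\kappa)\) points.

Suppose that the final matrix \(\bA^\xi\) is not \(\kappa\)-settled.
Then some test is zero at \(\xi\), but is not identically zero when the
coordinates in some set \(S\), with \(|S|\le\kappa\), are allowed to
vary. Multiply its numerator by \(f\) and by the numerators of all
tests that are nonzero at \(\xi\). Fix the coordinates outside \(S\) at
their values in \(\xi\). The result is a nonzero polynomial of degree
at most \(10\tau+2\) in each remaining variable. It is nonzero at some
point of \(\Lambda^S\), and the search could have moved there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Factor each \(M_e\) as a matrix with two columns times a matrix with
two rows. Then \(M(x)=M_0+UXV\) for some constant matrices \(U,V\). We
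maintain a point \(\omega\), initially zero.

After invertible row and column operations, assume that
\[
 M(\omega)=\begin{pmatrix}I_\rho&0\\0&0\end{pmatrix},\qquad
 U=\begin{pmatrix}U_1\\U_2\end{pmatrix},\qquad
 V=\begin{pmatrix}V_1&V_2\end{pmatrix}.
\]
The leading block of \(M(\omega+x)\) has determinant
\(\det(I+V_1U_1X)\). Its Schur complement is
\[
 U_2XV_2-U_2XV_1(I+U_1XV_1)^{-1}U_1XV_2=U_2X(I+V_1U_1X)^{-1}V_2.
\]
This is the upper left block of \(\bA^x\) for the block matrix
\[
 \bA=\begin{pmatrix}0&U_2\\V_2&-V_1U_1\end{pmatrix}.
\]

Use Lemma~\ref{lem:search} to find \(\xi\) such that \(\bA^\xi\) is
\(\kappa\)-settled. If the upper left block of \(\bA^\xi\) is nonzero,
then \(M(\omega+\xi)\) has rank greater than \(\rho\). In that case,
replace \(\omega\) by \(\omega+\xi\) and repeat with the original
matrices. Otherwise, Theorem~\ref{thm:settled} and \eqref{eq:group}
show that the Schur complement is identically zero. Then \(M(x)\) has
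rank \(\rho\), and we return \(\rho\) and \(\omega\).

Each repetition increases the rank, so there are polynomially many
repetitions. Over \(\mathbb Q\), take \(\Lambda\) to consist of
consecutive integers. All points used then have integer coordinates of
polynomial magnitude. Every matrix is computed from the input and these
points by a bounded number of matrix multiplications and Gaussian
eliminations, so the bit complexity is polynomial.
\end{proof}

\section{Applications to identity testing}\label{sec:applications}

A symbolic matrix with affine entries is read-twice if each variable
occurs in at most two entries.

\begin{corollary}\label{cor:read-twice}
The rank of a read-twice symbolic matrix, and a substitution attaining
it, can be found in deterministic polynomial time. In particular, one
can decide whether a read-twice determinant is zero.
\end{corollary}

\begin{proof}
A matrix with at most two nonzero entries has rank at most two, so
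Theorem~\ref{thm:main} applies.
\end{proof}

Corollary~\ref{cor:read-twice} covers maximum-rank completion of a
partially specified symmetric matrix. It also covers every submatrix of
the sum of a Tutte matrix and an arbitrary constant matrix. The latter
class contains the matrices treated in \cite{CG} and in \cite{GI}.

An algebraic branching program is an acyclic digraph with two terminals
and affine labels on its arcs. It computes the sum, over all directed
paths from the first terminal to the second, of the product of the
labels. It is read-twice if each variable occurs in at most two labels.
No order is imposed on the variables.

\begin{corollary}\label{cor:abp}
One can decide in deterministic polynomial time whether a read-twice
algebraic branching program computes the zero polynomial.
\end{corollary}

\begin{proof}
Let \(W\) be the weighted adjacency matrix. The program computes an
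entry of \((I-W)^{-1}\), and \(\det(I-W)=1\) by acyclicity. Up to sign,
this entry is a minor of the read-twice matrix \(I-W\).
\end{proof}

The principal-minor equivalence test of \cite{CGGR} can be recovered in
the same way. Let \(P_1,P_2\) be square matrices indexed by \(E\). Put
\(Y=\operatorname{diag}(x_e:e\in E)\) and \(f_i=\det(I+YP_i)\). The
principal minors agree exactly when \(f_1=f_2\). Both polynomials are
multiaffine with constant term one. They are therefore equal exactly
when \(\partial_ef_1/f_1=\partial_ef_2/f_2\) for every \(e\). Since
\[
 \frac{\partial_ef_i}{f_i}=\bigl(P_i(I+YP_i)^{-1}\bigr)(e,e),
\]
each of these conditions is the vanishing of a bordering of the
determinant of \((I+YP_1)\oplus(I+YP_2)\) by a constant row and column.
Every variable has a coefficient of rank at most two in that matrix.

\section{A question for higher rank}\label{sec:open-question}

\begin{question}
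Fix \(\rho\ge3\). Can the rank of \(M_0+\sum_ex_eM_e\) be computed in
deterministic polynomial time when every \(M_e\) has rank at most
\(\rho\)?
\end{question}

The pivot identities, the reduction to a full critical network, and the
local search all extend to blocks of order \(\rho\). A positive answer
would follow from an analogue of Theorem~\ref{thm:settled} with
polynomially many explicit tests of bounded degree and a constant
\(\kappa\).

Our proof uses blocks of order two in two essential ways. The equation
\(R_eC_e=0\) determines \(R_e\) from \(C_e\) up to a scalar, which
gives Lemma~\ref{lem:identity}. The degree bound on the adjugate makes
both kernel vectors multiaffine, which gives
Lemma~\ref{lem:factorization}. Neither argument applies to larger
blocks.

\end{document}
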